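\documentclass[a4paper, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Cexp}{\mathbb{C}_{\exp}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\Wbar}{\overline{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}
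\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Exponential-algebraic closedness over hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03C65, 11U09, 32H30}
\keywords{Exponential field, exponential-algebraic closedness, strong extension, Ax--Schanuel}

\begin{document}

\begin{abstract}
We prove Zilber's exponential-algebraic closedness conjecture, in every dimension, for perfectly rotund varieties whose projection to the additive group is a hypersurface, and we show that the solutions are Zariski dense. We also show that the exponential of any algebraic hypersurface, other than a hyperplane of rational slope, meets every curve in the torus which is not contained in a coset. Both results come from a maximum principle on a power of a curve.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

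\subsection{Strong extensions and the complex exponential}

Exponential fields have a good model theory when only strong embeddings are allowed. Zilber \cite{Zil} amalgamated strong extensions to build his quasiminimal exponential field. Aslanyan, Henderson, Kamsma and Kirby \cite{AHKK} showed that, for fields with very full kernel, free amalgamation of strong extensions gives a stable independence relation. To bring this theory to bear on $\Cexp$ one needs to know that the systems of equations which describe strong extensions have complex solutions.

We write $\G^n=\C^n\times(\C^\times)^n$, with coordinates $(z,y)$ and first projection $\pi$. The graph of coordinatewise exponentiation is $\Gamma\subseteq\G^n$. For $q\in\Z^n$ we put $qz=\sum q_jz_j$ and $y^q=\prod y_j^{q_j}$. If $B\leq\Z^n$ is a subgroup, $z_B$ and $y_B$ are the tuples of these functions for $q$ in a basis of $B$.

\begin{definition}
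Let $V\subseteq\G^n$ be an irreducible closed subvariety, and let $V_B$ be the Zariski closure of its image under $(z_B,y_B)$. We say that $V$ is
\begin{itemize}
\item \emph{free} if neither $qz$ nor $y^q$ is constant on $V$, for any $q\neq0$;
\item \emph{rotund} if $\dim V_B\geq\rk B$ for all $B$;
\item \emph{perfectly rotund} if it is free, $\dim V=n$, and $\dim V_B>\rk B$ whenever $0<\rk B<n$.
\end{itemize}
\end{definition}

\begin{conjecture}[Exponential-algebraic closedness]\label{conj}
Every free and rotund variety meets $\Gamma$.
\end{conjecture}

Bays and Kirby \cite{BK} proved that this conjecture implies the quasiminimality of $\Cexp$. The perfectly rotund varieties describe the minimal strong extensions of predimension zero, which are the building blocks in their argument.

The known cases are organised by the additive projection $\pi(V)$. Brownawell and Masser \cite{BM} treated $\dim\pi(V)=n$; see also \cite{DFT, AKM}. Mantova and Masser \cite{MM} treated $\dim\pi(V)=1$, which settles $n=2$, and asked about the other dimensions. Gallinaro \cite{Gal} treated products $L\times W$ with $L$ a linear space, and this led to the quasiminimality of complex powers \cite{GK}. There is a survey in \cite{AG}.

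\subsection{The main theorems}

We consider the next case after that of Brownawell and Masser, where $\pi(V)$ has codimension one.

\begin{theorem}\label{thm:main}
Let $V\subseteq\G^n$ be perfectly rotund, with $\dim\pi(V)=n-1$. Then $V\cap\Gamma$ is Zariski dense in $V$.
\end{theorem}

There is no restriction on $n$, on the hypersurface or its behaviour at infinity, or on how the fibres of $\pi$ vary. In particular the equations may involve iterated exponentials. When the fibres are not contained in cosets, we do not need perfect rotundity.

\begin{theorem}\label{thm:curve}
Let $V\subseteq\G^n$ be irreducible of dimension $n$, with $\dim\pi(V)=n-1$. Suppose that for each $q\neq0$ the function $qz$ on $V$ is non-constant, and $y^q$ is transcendental over $\C(z)$. Then $V\cap\Gamma$ is Zariski dense in $V$.

In particular, let $X\subseteq\C^n$ be an irreducible hypersurface not of the form $qz=\mathrm{const}$, and let $W\subseteq(\C^\times)^n$ be an irreducible curve not contained in a coset of a proper subtorus. Then $\exp(X)\cap W$ is infinite.
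\end{theorem}

\begin{example}
Let $p\in\C[x_1,\dots,x_d]$ be any polynomial which is not a $\Q$-linear form plus a constant. Taking $X$ to be the graph of $p$, we see that the system
\[
e^{x_j}=e^{p(x_1,\dots,x_d)}+j\qquad(j=1,\dots,d)
\]
has a Zariski dense set of solutions. The density statement also has content for $n=2$. It applies to the surface $z_1^9+z_2^9=1$, $y_1+y_2=1$, for which density is left open in \cite{MM}.
\end{example}

These theorems fall short of Conjecture~\ref{conj}, and they do not give quasiminimality. In section~\ref{sec:general} we show that removing perfect rotundity from Theorem~\ref{thm:main} would involve an arithmetic problem of a different kind. Among perfectly rotund varieties, our method leaves the following open.

\begin{question}
Does Theorem~\ref{thm:main} hold for all $n$ when $\dim\pi(V)=n-2$?
\end{question}

\subsection{Overview of the paper}

Section~2 collects the results we quote. In section~3 we regard $V$ as a family of curves, and use induction to solve those equations which are constant along the curves. In section~4 we show that if there are no solutions then all approximate solutions lie near certain exceptional points. Section~5 constructs an exponential polynomial which vanishes to high order at these points. Theorems~\ref{thm:main} and~\ref{thm:curve} are proved in section~6.

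\subsection{Newton's method versus the maximum principle}

The proofs in \cite{BM, AKM, Gal} locate an approximate solution and then correct it. For a general hypersurface we do not know where to look, so we argue by contradiction. As in \cite{MM}, the absence of solutions yields a function with impossible growth.

The difficulty is that several equations have to be solved at once. We deal with it by writing a point of an $N$-dimensional torus as a product of $N$ points of the curve. The condition that all but one of the factors are trivial is given by $N-1$ elementary symmetric functions, and these grow at the ends of the curve.

The other ingredients have precedents. Our maximum principle is the one for $q$-plurisubharmonic functions \cite{HM}. The dimension count in section~5 is close to those in the greatest common divisor estimates of Corvaja and Zannier \cite{CZ} and in Tsimerman's proof of the Ax--Schanuel theorem \cite{Tsi}. The fixed point argument in section~4 is a version of the method of \cite{BM}.

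\section{Rotundity and the Ax--Schanuel theorem}

\subsection{Dominant varieties and hyperplane sections}

\begin{fact}[{\cite[Proposition~2]{BM}}]\label{fact:BM}
If $V\subseteq\G^n$ is irreducible and $\dim V=\dim\pi(V)=n$, then $V\cap\Gamma$ is Zariski dense in $V$.
\end{fact}

The cited result gives one point. Density follows by adding a variable, as explained in \cite[Section~1]{MM}.

\begin{lemma}\label{lem:slice}
Let $V\subseteq\G^m$ be free, with $\dim V_B>\rk B$ for all $B\neq0$, and let $Z\subsetneq V$ be Zariski closed. Then there is a perfectly rotund $V'\subseteq V$, not contained in $Z$, with $\dim\pi(V')=\dim\pi(V)$.
\end{lemma}

\begin{proof}
Let $Y$ be irreducible of dimension at least $2$, and let $f$ range over countably many morphisms defined on $Y$. A very general hyperplane section $Y'$ is irreducible, and it meets the general fibre of $f$ when that fibre has positive dimension. So $\dim f(Y')=\min(\dim f(Y),\dim Y-1)$. Apply this repeatedly to $V$, with the maps $\pi$, $qz$, $y^q$ and $(z_B,y_B)$, until the dimension is $m$.
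\end{proof}

\subsection{Differential forms}

\begin{fact}[{\cite[Theorem~3]{Ax}}]\label{fact:Ax}
Let $F$ be a field of characteristic zero and $\calD$ a set of derivations of $F$, with constant field $K$. Suppose that $z\in F^r$ and $y\in(F^\times)^r$ satisfy $Dy_j=y_jDz_j$ for all $D\in\calD$ and all $j$. Put $A=\{q\in\Z^r: qz\in K\}$. Then
\[
\td_KK(z,y)\geq r-\rk A+\rk(Dz_j)_{D,j}.
\]
\end{fact}

Note that $y^q\in K$ for $q\in A$.

\begin{lemma}\label{lem:forms}
Let $k\subseteq F$ be fields of characteristic zero, $z\in F^r$ and $y\in(F^\times)^r$. If the forms $dy_j/y_j-dz_j\in\Omega_{F/k}$ are linearly dependent over $F$, then $\td_kk(z_A,y_A)<\rk A$ for some $A\leq\Z^r$. In particular, the forms are independent if $z$ is algebraically independent over $k$.
\end{lemma}

\begin{proof}
We may assume that $F=k(z,y)$. Put $d=\td_kF$. The $k$-derivations which annihilate the forms make up a space $\calD$ of dimension at least $d-r+1$. An element of $\calD$ which kills $z$ is zero, so $(Dz_j)$ has rank $\dim\calD$. Fact~\ref{fact:Ax} now gives $\td_KF\geq d-\rk A+1$. Hence $\td_kK<\rk A$, and $K$ contains $z_A$ and $y_A$.
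\end{proof}

\section{The family of curves}

Until the end of section~6, $V$ satisfies the hypotheses of Theorem~\ref{thm:main} or of Theorem~\ref{thm:curve}, and $X$ is the Zariski closure of $\pi(V)$. By induction we assume Theorem~\ref{thm:main} for smaller $n$. We fix a nonzero regular function $H$ on $V$, and look for a point of $V\cap\Gamma$ at which $H\neq0$. We write
\[
\delta_j=y_je^{-z_j},\qquad \omega_j=d\log\delta_j=dy_j/y_j-dz_j ,
\]
so that $\Gamma$ is given by $\delta=1$.

\subsection{Spreading out}

Let $B$ be the group of those $q$ for which $y^q$ is algebraic over $\C(X)$. It is a direct summand of $\Z^n$, so after a change of coordinates $B=\Z^m\times\{0\}$. Put $N=n-m$.

\begin{lemma}\label{lem:N}
We have $N\geq2$, and $\omega_1,\dots,\omega_n$ are linearly independent over $\C(V)$.
\end{lemma}

\begin{proof}
Since $z_1$ is non-constant, $n\geq2$. This gives $N\geq2$ if $m=0$. If $m>0$ then $V$ is perfectly rotund and $m<n$, so $m<\dim V_B\leq n-1$.

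By Lemma~\ref{lem:forms} it remains to see that $V$ is rotund. In the case of Theorem~\ref{thm:curve} this holds because, for $A\neq0$, we have $\td\C(z_A)\geq\rk A-1$ and $y_A$ is not algebraic over $\C(z)$.
\end{proof}

\begin{construction}\label{con}
The field $\C(V)$ has transcendence degree $1$ over $\C(X)$. Over a finite extension $F$ of $\C(X)$, which we enlarge as needed, it determines a smooth, projective, geometrically connected curve $\Wbar$. The functions $y_1,\dots,y_m$ are constant on $\Wbar$, and no non-trivial monomial in $y_{m+1},\dots,y_n$ is.

Choose $w_0\in\Wbar(F)$ which is not a zero or pole of any $y_j$. By Riemann--Roch there is a nonzero function $f$ on $\Wbar$, with a pole only at $w_0$, which vanishes at all these zeros and poles. Put $b=1/f$, and let $W$ be the complement of the zeros of $f$.

Now choose a polynomial $\Delta(z)$ and a smooth affine variety $U$ with function field $F$, such that $z:U\to X\setminus\{\Delta=0\}$ is finite and \'etale. To \emph{shrink} $U$ is to multiply $\Delta$ by a polynomial which is not identically zero on $X$. After enlarging $F$ and shrinking, $\Wbar$ extends to a smooth projective family over $U$, with the following properties.
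\begin{enumerate}
\item The map $b:W\to U\times\C$ is finite, and the divisor of zeros of $b$ is $\nu w_0$ for some $\nu\geq1$. The $y_j$ are units on $W$, and $y_1,\dots,y_m$ are units on $U$.
\item The zeros and poles of $y_1,\dots,y_n$, of $H$ and of $\omega_1\wedge\dots\wedge\omega_n$ form a finite union of disjoint sections of $\Wbar\to U$. We call them the \emph{special sections}.
\item The forms $\omega_1,\dots,\omega_m$, together with $N-1$ of the $dz_j$, are a basis of the cotangent bundle of $U$.
\end{enumerate}
From now on $\Wbar$ and $W$ denote the total spaces. Let $W^\circ$ be the complement of the special sections in $\Wbar$. It is affine, and $(z,y)$ maps it into $V\setminus\{H=0\}$. So it is enough to find a point of $W^\circ$ at which $\delta=1$.
\end{construction}

We shrink $U$ finitely many more times in section~4, and then keep it fixed.

\subsection{The base}

Put
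\[
S=\{u\in U:\delta_1(u)=\dots=\delta_m(u)=1\}.
\]
By (3), this is a closed complex submanifold of $U$ of pure dimension $N-1$. Let $\calD$ be the space of derivations of $F$ which annihilate $\omega_1,\dots,\omega_m$. It has dimension $N-1$ and is closed under brackets. The regular vector fields in $\calD$ span the tangent spaces of $S$.

Let $Y=(Y_{m+1},\dots,Y_n)$ be indeterminates, and extend $\calD$ to $F(Y)$ by $DY_j=Y_jDz_j$. For $P\in\C[U][Y^{\pm1}]$ we write $\widehat P$ for the holomorphic function on $S$ obtained by putting $Y_j=e^{z_j}$. Then $D\widehat P=\widehat{DP}$ for regular $D\in\calD$.

\begin{proposition}\label{prop:base}
If $P\neq0$ then $\widehat P$ is nonzero at some point of $S$.
\end{proposition}

\begin{proof}
First we show that $S$ is Zariski dense in $U$. If $m=0$ then $S=U$. Otherwise $V$ is perfectly rotund, so Lemma~\ref{lem:slice} applies to $V_B$. The additive projection of $V_B$ has dimension $m$ or $m-1$. By Fact~\ref{fact:BM} or the induction hypothesis, applied to the subvarieties given by the lemma, $V_B\cap\Gamma$ is dense in $V_B$. The map $U\to V_B$ is dominant, so $S$ is dense in $U$.

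Next we show that the constant field $K$ of $\calD$ in $F(Y)$ is $\C$. Apply Fact~\ref{fact:Ax} to $z$ and $y'=(y_1,\dots,y_m,Y)$. The matrix $(Dz_j)$ has rank $N-1$, because $F$ is algebraic over $\C(z)$. Since $\td_\C F(Y)=n-1+N$, we obtain $\td_\C K\leq\rk A$, where $A=\{q:qz\in K\}$. So it is enough to show that $A=0$.

If $m=0$ then $\calD$ contains all derivations of $F$ over $\C$, and $A=0$ because no $qz$ is constant. If $m>0$ then $\dim V_A\leq\td\C(z_A,y'_A)\leq\rk A$, while $\rk A<n$ because $\calD\neq0$. So $A=0$ by perfect rotundity.

The terms $p_\alpha Y^\alpha$ of $P$ are therefore linearly independent over $K$. By the Wronskian criterion there are compositions $\theta_i$ of regular vector fields in $\calD$ such that
\[
\det\bigl(\theta_i(p_\alpha Y^\alpha)\bigr)=\Theta\prod_\alpha Y^\alpha,\qquad 0\neq\Theta\in\C[U].
\]
Take a point of $S$ where $\Theta\neq0$. If $\widehat P$ vanished near it, the columns of this matrix would sum to zero there.
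\end{proof}

\subsection{Sizes}

The letters $C$ and $c$ denote positive constants, which depend only on the algebraic data and may change from line to line. For $u\in U$ put
\[
\lambda(u)=1+\log^+\|z\|+\log^+(1/|\Delta(z)|).
\]
A quantity is \emph{moderate} if its absolute value is at most $e^{C\lambda}$. Regular functions on $U$ are moderate, as they are integral over $\C[X][1/\Delta]$. In the same way, (1) gives
\begin{equation}\label{eq:y}
\bigl|\log|y_j(w)|\bigr|\leq C(\log^+|b(w)|+\lambda)\qquad(w\in W).
\end{equation}
The function $(y_j/y_j(w_0)-1)^\nu/b$ is regular on $W$, and so is the function obtained by inverting $y_j/y_j(w_0)$ in it. Hence
\begin{equation}\label{eq:b}
\bigl|(y_j(w)/y_j(w_0))^{\pm1}-1\bigr|\leq|b(w)|^{1/\nu}e^{C\lambda}\qquad\text{if }|b(w)|\leq1.
\end{equation}

We fix closed embeddings of our affine varieties in affine spaces. A regular vector field is bounded by a power of $2+\|\cdot\|$, so its flow exists for a time given by a negative power of $2+\|\cdot\|$. It follows that closed regular forms which are a basis of the cotangent bundle of $U$ integrate to coordinates on a polydisc of radius $e^{-C\lambda(u)}$ about each $u\in U$. The same holds about $s(u)$, where $s$ is a special section, for closed forms which are regular and a basis along $s$. On these \emph{standard polydiscs}, any given function which is regular along $U$ or $s$ is moderate, as are its derivatives.

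\section{Approximate solutions}

\subsection{Deficient sections}

Let $s$ be a special section. Let $\Lambda_s$ be the group of those $q$ for which $y^q$ has neither a zero nor a pole along $s$. It is a direct summand of $\Z^n$, it contains $B$, and it has rank $n$ or $n-1$. For $q\in\Lambda_s$ let $c_q=y^q\circ s$, a unit on $U$, and put $\omega^s_q=dc_q/c_q-d(qz)$.

\begin{definition}
The section $s$ is \emph{deficient} if the forms $\omega^s_q$, for $q$ in a basis of $\Lambda_s$, are linearly dependent over $F$. A point $u\in U$ is \emph{exceptional} for a deficient section $s$ if $c_q(u)=e^{qz(u)}$ for all $q\in\Lambda_s$.
\end{definition}

Exceptional points lie in $S$. Since $\dim U=n-1$, every section with $\rk\Lambda_s=n$ is deficient.

For the rest of this section, when working near $s$ we use a basis of $\Z^n$ which extends a basis of $\Lambda_s$, and we number the functions $z_j,y_j,c_j,\delta_j$ accordingly. We also fix a rational function $t$ with a simple zero along $s$. We shrink $U$ so that all the generic non-vanishing statements below hold at every point of $U$, or of $s$.

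\begin{lemma}\label{lem:deficient}
Let $s$ be deficient. We can choose the basis and an integer $a\leq\rk\Lambda_s$ so that the following hold, with $x=(z_1,\dots,z_{a-1})$ and $z'=(z_{a+1},\dots,z_n)$.
\begin{enumerate}
\item[(i)] The tuple $(x,z')$ is a transcendence basis of $F$, and $z_a,c_1,\dots,c_a$ are algebraic over $\C(x)$. In particular $X=X_0\times\C^{n-a}$ for some $X_0\subseteq\C^a$.
\item[(ii)] The forms $\omega^s_j$ with $j<a$ are a basis for the span of $dx$. Those with $a<j\leq\rk\Lambda_s$ are independent modulo $dx$.
\item[(iii)] Let $\partial$ be the rational vector field on $\Wbar$ with $\partial t=1$, $\partial z'=0$ and $\omega_j(\partial)=0$ for $j<a$. Then $\partial$ is regular along $s$, and $\omega_a(\partial)$ is $t^{\kappa-1}$ times a unit along $s$, for some $\kappa\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:forms} gives a direct summand $A$ of $\Lambda_s$, of rank $a$, with $\td\C(z_A,c_A)<a$. As $X$ is a hypersurface, $\td\C(z_A)\geq a-1$. This gives (i), for a basis which begins with a suitably ordered basis of $A$. For (ii), apply the last sentence of Lemma~\ref{lem:forms} over $\C$ and over $\C(x)$.

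By (ii), the functions $h_j=\log\delta_j$ for $j<a$, together with $z'$ and $t$, are local coordinates along $s$. So $\partial$ is regular there. Suppose that $\omega_a(\partial)=0$. Then in these coordinates $h_a=\log\delta_a$ is independent of $t$. On $t=0$ it is a function of $x$, and so of $h_1,\dots,h_{a-1}$. Hence $\omega_1,\dots,\omega_a$ are dependent, contrary to Lemma~\ref{lem:N}. This proves (iii).
\end{proof}

\subsection{Where the approximate solutions lie}

\begin{proposition}\label{prop:approx}
Suppose that $\delta\neq1$ everywhere on $W^\circ$. Then there are $c,C_0>0$ with the following property. If $w\in W$ lies over $u\in U$ and
\[
\|\delta(w)-1\|\leq\eps,\qquad 0<\eps\leq e^{-C_0\lambda(u)},
\]
then $u$ is within $\eps^c$ of an exceptional point for some deficient section.
\end{proposition}

\begin{proof}
Call a quantity \emph{small} if it is at most $\eps^c$ in absolute value. The constant $c$ will decrease finitely many times. By taking $C_0$ large, we ensure that the product of a small quantity and a moderate one is small. We will use the inverse function theorem in the following form. If a holomorphic map on a standard polydisc is moderate, has small value at the centre, and has a derivative there with moderate inverse, then it has a zero at small distance from the centre.

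\emph{Step 1: $w$ is close to a special section.} Suppose that $w\in W^\circ$. The vector fields dual to $\omega_1,\dots,\omega_n$ are regular on $W^\circ$. So $\delta(W^\circ)$ contains the ball of radius $(2+\|w\|)^{-C}$ about $\delta(w)$, where the norm is that of the affine variety $W^\circ$. Since $\delta$ omits $1$, the number $1/\|w\|$ is small. The map $\Wbar\to U$ is proper, so by the \L ojasiewicz inequality $w$ lies in a standard polydisc about $s(u)$ for some special $s$, and $t(w)$ is small. This conclusion is trivial if $w\notin W^\circ$. In either case $c_j(u)e^{-z_j(u)}-1$ is small for $j\leq\rk\Lambda_s$.

\emph{Step 2: $s$ is deficient.} Suppose not. Then $\rk\Lambda_s=n-1$, and $y_n$ is $t^\mu$ times a unit along $s$, with $\mu\neq0$. As $w\in W$, we have $t(w)\neq0$. Write $t=t(w)e^\tau$, and regard $\log\delta$ as a function of $\tau$ and a point of $U$.

For $j<n$ the derivatives of $\log\delta_j$ along $U$ differ by small amounts from the forms $\omega_j^s$, which are a basis. The derivatives in $\tau$ are small for $j<n$, and close to $\mu$ for $j=n$. So the derivative of $\log\delta$ has moderate inverse. We get a point with $\delta=1$ at which $t$ is small and nonzero. It lies in $W^\circ$, a contradiction.

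\emph{Step 3: solving all but one equation.} Use the coordinates of Lemma~\ref{lem:deficient}. By (ii), a small change in $x$ gives a point $u_0\in U$ at which $c_j=e^{z_j}$ for all $j<a$. There $c_ae^{-z_a}=e^r$, with $r$ small.

Let $U_0$ be the connected component through $u_0$ of the set on which $z_1,\dots,z_a$ take the same values as at $u_0$. Let $\Delta_0(z')$ be the result of substituting these values in $\Delta$. By (i), $U_0$ is a finite \'etale cover of $\{z':\Delta_0(z')\neq0\}$, and $c_1,\dots,c_a$ are constant on it.

Suppose that $r=0$. By (ii), we can solve the equations $c_j=e^{z_j}$ for $a<j\leq\rk\Lambda_s$ by a small move inside $U_0$. This gives the required exceptional point.

\emph{Step 4: the case $r\neq0$ does not occur.} Suppose that $r\neq0$, and put $\ell=\log(1/|r|)$, so that $\ell\geq cC_0\lambda(u)$. In a standard polydisc about any point of $s(U_0)$, the equations $\delta_j=1$ for $j<a$ determine $x$ as a holomorphic function of $(z',t)$. Integrating (iii), we find that on their solution set
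\begin{equation}\label{eq:residual}
\log\delta_a=r+t^\kappa g(z',t),
\end{equation}
where $g$ and $1/g$ are moderate. If $a=n$ we solve for $t$ and have a contradiction at once. So assume that $a<n$.

Put $\rho=M\ell$, where the constant $M\geq1$ will be chosen below. The polynomial $\Delta_0$ has bounded degree. Evaluating it at $u_0$ shows that one of its coefficients is at least $e^{-C\lambda(u)}$ in absolute value. Hence there is $k\in\Z^{n-a}$, of norm at most $C\rho$, such that $|\Delta_0|\geq e^{-C\lambda(u)}$ on the ball $\mathcal B$ of radius $2\rho$ about $2\pi ik$. This follows by rescaling and compactness, because a nonzero polynomial cannot vanish on $i\R^{n-a}$.

Choose a section of $U_0$ over $\mathcal B$. On it $\lambda\leq C(\lambda(u)+\log\rho)$, which is as small a multiple of $\ell$ as we please, if $C_0$ is large in terms of $M$. So the right side of \eqref{eq:residual} has a zero $t=t(z')$ which is holomorphic on $\mathcal B$ and satisfies $\log|t|=-\ell/\kappa+O(\lambda)$. We obtain a holomorphic map $\phi:\mathcal B\to W^\circ$, compatible with the coordinates $z'$, such that
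\[
\delta_j\circ\phi=1\quad(j\leq a),\qquad\bigl|\log|y_j\circ\phi|\bigr|\leq C\ell\quad(j>a).
\]
Here $C$ does not depend on $M$.

Choose branches of $\log(y_j\circ\phi)$ whose imaginary parts at the centre lie in $[-\pi,\pi]$. By the Borel--Carath\'eodory inequality they are bounded by $C\ell$ on the concentric closed ball of radius $\rho$. For $M$ large, the map
\[
z'\longmapsto 2\pi ik+\bigl(\log y_j(\phi(z'))\bigr)_{j>a}
\]
therefore sends that ball into itself. By Brouwer's theorem it has a fixed point, and the image of that point under $\phi$ has $\delta=1$. This is a contradiction.
\end{proof}

\section{The auxiliary function}

The exceptional points solve overdetermined systems of equations. There may still be many of them: for example, $X$ may have a Zariski dense set of points in $2\pi i\Z^n$. We show that an exponential polynomial of low degree can vanish to high order at all of them.

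For an integer $L\geq2$, let $T=T(L)$ be the largest integer with $T^{N-1}<L^N$. Then $L/T\to0$ as $L\to\infty$.

\begin{lemma}\label{lem:jets}
There is a nonzero $P\in\C[U][Y^{\pm1}]$, with exponents of norm at most $CL$, such that $\widehat P$ vanishes to order at least $T$ on $S$ at every exceptional point.
\end{lemma}

\begin{proof}
By taking a product, it is enough to treat a single deficient section $s$. Extend the standard basis of $B$ to a basis of $\Lambda_s$ by vectors $q_1,\dots,q_d\in\{0\}\times\Z^N$, where $1\leq d\leq N$. In the ring $F[Y^{q_1},\dots,Y^{q_d}]$, let $I$ be the maximal ideal generated by the elements $Y^{q_i}-c_{q_i}$. Its residue field is $F$. For $D\in\calD$ we have
\[
D(Y^{q_i}-c_{q_i})\equiv-c_{q_i}\,\omega^s_{q_i}(D)\pmod I.
\]
The forms $\omega_1,\dots,\omega_m$ are independent and $s$ is deficient. So the derivations which preserve $I$ form a subspace $\calD_s\subseteq\calD$ of codimension $d'\leq d-1$. Let $D_1,\dots,D_{d'}$ span a complement.

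Let $I_k$ consist of those $P$ such that $\theta P\in I$ for every composition $\theta$ of fewer than $k$ elements of $\calD$. It is an ideal, by the Leibniz rule. Since $\calD$ is closed under brackets, we can reorder any composition, modulo shorter ones, so that elements of $\calD_s$ are applied last. Hence $I_{k+1}$ is cut out in $I_k$ by the conditions
\[
D_1^{a_1}\cdots D_{d'}^{a_{d'}}P\in I,\qquad a_1+\dots+a_{d'}=k.
\]
On $I_k$ each of these is a single $F$-linear condition. So $I_T$ has codimension at most $T^{d-1}<L^d$ over $F$. It therefore contains a nonzero $P$ of degree less than $L$ in each $Y^{q_i}$, and we can clear denominators so that the coefficients are regular on $U$.

If $\theta$ is a composition of fewer than $T$ regular vector fields in $\calD$, then $\theta P$ has regular coefficients and lies in $I$. So $\theta\widehat P$ vanishes at the exceptional points for $s$.
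\end{proof}

\begin{proposition}\label{prop:aux}
Suppose that $\delta\neq1$ everywhere on $W^\circ$, and let $P$ be as in Lemma~\ref{lem:jets}. If $w\in W$ lies over $u\in S$ and $\|\delta(w)-1\|\leq\eps$, where $0<\eps\leq1$, then
\[
\log|\widehat P(u)|\leq-cT\log(1/\eps)+CL\|\re z(u)\|+C_L\lambda(u).
\]
Here $c$ and $C$ do not depend on $L$, while $C_L$ may.
\end{proposition}

\begin{proof}
Use the coordinates given by (3) of Construction~\ref{con}. In a standard polydisc about $u$, the set $S$ is a coordinate subspace, and on it
\begin{equation}\label{eq:trivial}
\log|\widehat P|\leq CL\|\re z(u)\|+C_L\lambda(u).
\end{equation}
If $\eps>e^{-C_0\lambda(u)}$, the result follows from this by increasing $C_L$. Otherwise Proposition~\ref{prop:approx} gives an exceptional point within $\eps^c$ of $u$. After increasing $C_0$, this point lies in the half polydisc. The function $\widehat P$ vanishes there to order $T$, so the Schwarz lemma improves the bound at $u$ by a factor $(\eps^ce^{C\lambda})^T$.
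\end{proof}

\section{The maximum principle}

\subsection{Symmetric functions}

For $b_1,\dots,b_N\in\C$, let $e_k$ be the $k$th elementary symmetric function, and put $E=\max_{2\leq k\leq N}|e_k|$. Then $E=0$ if and only if at most one $b_i$ is nonzero. We need a quantitative version.

\begin{lemma}\label{lem:sym}
If $|b_1|\geq|b_2|\geq\dots\geq|b_N|$ then $E\geq c\,\max(1,|b_1|)\,\min(1,|b_2|)^N$.
\end{lemma}

\begin{proof}
We may assume that $b_2\neq0$. Put $r=\min(1,|b_2|)/(2N+2)$. Jensen's formula for $\prod(\zeta-b_i)$ on the circle $|\zeta|=r$ gives
\[
|b_1||b_2|r^{N-2}\leq\prod_i\max(r,|b_i|)\leq r^N+N|b_1|r^{N-1}+NE.
\]
The first two terms on the right add up to at most half of the left side. So $E\geq c|b_1|\min(1,|b_2|)^{N-1}$. Finally, $|b_1|\geq\max(1,|b_1|)\min(1,|b_2|)$.
\end{proof}

\subsection{Products of points on the curve}

Let $W^N$ be the $N$-fold fibre product of $W$ over $U$. Define $\sigma:W^N\to(\C^\times)^N$ by
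\[
\sigma_j(w_1,\dots,w_N)=y_j(w_0)\prod_{i=1}^N\frac{y_j(w_i)}{y_j(w_0)}\qquad(m<j\leq n).
\]
Let $\calV$ be the set of points of $W^N$ which lie over $S$ and satisfy $\sigma_j=e^{z_j}$ for $m<j\leq n$. It is cut out by $N$ equations in a closed submanifold of dimension $2N-1$. So it is a closed analytic set, of dimension at least $N-1$ at each of its points. We regard $e_k$ and $E$ as functions on $W^N$ by putting $b_i=b(w_i)$.

\begin{lemma}\label{lem:start}
For every nonzero $P\in\C[U][Y^{\pm1}]$ there is a point of $\calV$ at which $E\neq0$ and $\widehat P\neq0$.
\end{lemma}

\begin{proof}
The generic fibre of $W$ maps to a curve in the $N$-dimensional torus which is not contained in a coset. Multiplying a proper irreducible subvariety of the torus by this curve increases its dimension, since otherwise a translate of the curve would lie in its stabiliser. So $W^N\to U\times(\C^\times)^N$ is dominant. The image of the dense open set $\{E\neq0\}$ therefore contains $\{P_0\neq0\}$, for some nonzero $P_0\in\C[U][Y^{\pm1}]$. Apply Proposition~\ref{prop:base} to $P_0P$.
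\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:curve}]
Suppose for a contradiction that $\delta\neq1$ everywhere on $W^\circ$. Let $P$ be as in Lemma~\ref{lem:jets}, for a value of $L$ to be chosen.

Consider a point of $\calV$ with $E\neq0$. Order the $w_i$ so that $|b_1|\geq\dots\geq|b_N|$, and put
\[
\beta=\log^+|b_1|,\qquad\gamma=\log^+(1/|b_2|).
\]
By Lemma~\ref{lem:sym} and \eqref{eq:y},
\begin{equation}\label{eq:two}
-\log E\leq-\beta+N\gamma+C,\qquad\|\re z\|\leq C(\beta+\lambda).
\end{equation}
We have $\delta_j(w_1)=1$ for $j\leq m$, and $\delta_j(w_1)=\prod_{i\geq2}y_j(w_0)/y_j(w_i)$ for $j>m$. So if $\gamma\geq C\lambda$ then \eqref{eq:b} gives $\|\delta(w_1)-1\|\leq e^{-\gamma/2\nu}$, and Proposition~\ref{prop:aux} applies. If $\gamma<C\lambda$ we use \eqref{eq:trivial}. In both cases
\begin{equation}\label{eq:P}
\log|\widehat P|\leq-c_0T\gamma+CL\beta+C_L\lambda,
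\end{equation}
where $c_0>0$ and $C$ are independent of $L$.

Fix $L$ so large that $(N+1)CL/(c_0T)\leq\frac12$. From now on constants may depend on $L$. Define
\[
\Psi=-\log E+\frac{N+1}{c_0T}\log|\widehat P|+C_1\log|\Delta|.
\]
We have $\log|\Delta|\leq-\lambda+C\log(2+\|z\|)$. So if $C_1$ is large, \eqref{eq:two} and \eqref{eq:P} give
\[
\Psi\leq-\tfrac12\beta-\gamma-\lambda+C\log(2+\|z\|).
\]
Thus $\Psi\to-\infty$ as we approach any point where $E=0$. We put $\Psi=-\infty$ at those points, which makes $\Psi$ upper semicontinuous on $\calV$. By Lemma~\ref{lem:start}, $\Psi$ is finite at some point $p_0$.

Using \eqref{eq:two}, choose $c_1>0$ with $c_1\|\re z\|\leq(\beta+\lambda)/4$. For large $R$, consider the function
\[
\psi=\Psi+\frac{c_1}{2R}\re\sum_{j=1}^nz_j^2\qquad\text{on }\calV\cap\{\|z\|\leq R\},
\]
where the norm is Euclidean. Since $\re\sum z_j^2=2\|\re z\|^2-\|z\|^2$, we have
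\[
\psi\leq-\tfrac14(\beta+\lambda)-\frac{c_1\|z\|^2}{2R}+C\log(2+\|z\|).
\]
The sets on which $\beta$ and $\lambda$ are bounded are relatively compact in $W^N$, because $b$ is finite. So the set $\mathcal M$ on which $\psi$ attains its maximum is non-empty and compact. As $R\to\infty$, the value $\psi(p_0)$ stays bounded, while the supremum of $\psi$ on $\|z\|=R$ tends to $-\infty$. Hence for large $R$ we have $\|z\|<R$, $E\neq0$ and $\widehat P\neq0$ on $\mathcal M$.

Let $p\in\mathcal M$ have maximal norm in the affine variety $W^N$, and choose $l\geq2$ with $|e_l(p)|=E(p)$. Near $p$, impose on $\calV$ the $N-2$ equations
\[
e_k/e_l=e_k(p)/e_l(p)\qquad(2\leq k\leq N,\ k\neq l).
\]
Since $\dim_p\calV\geq N-1$, their solution set contains a non-constant holomorphic disc centred at $p$. On a small enough such disc $E=|e_l|$ and $\widehat P\neq0$, so $\psi$ is harmonic. It has a maximum at the centre, so it is constant, and the disc lies in $\mathcal M$. But the norm cannot attain its maximum at the centre of a non-constant holomorphic disc. This contradicts the choice of $p$.

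So $V\cap\Gamma$ has a point with $H\neq0$. As $H$ was arbitrary, $V\cap\Gamma$ is Zariski dense. The last statement of Theorem~\ref{thm:curve} is the case $V=X\times W$.
\end{proof}

\subsection{More general varieties}\label{sec:general}

Perfect rotundity was used in Lemma~\ref{lem:N} and Proposition~\ref{prop:base}. It ensures that $S$ has positive dimension and that the remaining exponentials can vary independently along it. Without it, Conjecture~\ref{conj} contains assertions about the values of exponentials at isolated points, even when $\pi(V)$ is a hypersurface.

\begin{example}
For $\alpha\in\C^\times$, let $V\subseteq\G^4$ be given by
\[
(2-z_1)y_1=2+z_1,\qquad z_2=-z_1^2/4,\qquad z_3=2\pi i\alpha y_2,\qquad y_4=y_3-1.
\]
It is free, and $\dim\pi(V)=3$. It is rotund, because $\delta$ has triangular Jacobian of rank $4$ in the coordinates $z_1,y_2,y_3,z_4$. Putting $z_1=2ix$, we see that $V$ meets $\Gamma$ if and only if
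\[
\alpha e^{x^2}\notin\Z\quad\text{for some root $x$ of }\tan x=x.
\]
We do not know how to prove this for every $\alpha$.
\end{example}

For perfectly rotund varieties with fibres of higher dimension, we are missing two things: a substitute for the functions $e_2,\dots,e_N$, and an analogue of Step~4 of Proposition~\ref{prop:approx}. Both use the fact that the fibres are curves.

\end{document}
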